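\documentclass[leqno,twoside,11pt]{amsart}
\usepackage{amssymb,esint}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Wt}{\widetilde W}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}

\title[energy minimizers in thin shells]
{The existence of energy minimizers\\ in thin elastic shells}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\begin{abstract}
We study the minimization of the nonlinear elastic energy:
$$\frac1h\int_{S^h}W(\nabla u)\;+\;\mbox{potential of the loads},$$
in shells $S^h$ of thickness $h$ around a smooth compact surface $S$. The
boundary is free, and the loads are of order $h^2$, which allows for rotations
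of order one. The density $W$ is frame indifferent, nondegenerate and
$\mathcal C^2$ near $SO(3)$. If $S$ has a boundary, we also take
$D^2W(\Id)$ isotropic. No convexity and no upper growth bound is assumed.
We prove that for small $h$ the minimum is attained, and that every minimizer
is $\mathcal C^{1,1/4}$ up to the boundary, has uniformly small strain and
solves the Euler-Lagrange equations.

We also show that the existence problem for the nonlinear shell model of
Koiter has a negative answer. For every closed $S$ and every thickness, there
are arbitrarily small smooth loads under which Koiter's energy has no minimizer.
\end{abstract}

\section{Introduction}

This paper concerns the total energy of a nonlinearly elastic shell:
\begin{equation}\label{J}
J^h(u)=\frac1h\int_{S^h}W(\nabla u)
+h^2\int_S\fint_{-h/2}^{h/2}\Phi\big(x,u(x+t\vec n(x))\big)\dd t\dd x,
\end{equation}
where $S^h$ is the layer of thickness $h$ around a surface $S\subset\R^3$,
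$W$ is the stored energy density and $\Phi$ is the potential of the loads.
We ask whether $J^h$ has a minimizer, and whether minimizers solve the
equilibrium equations. The factor $h^2$ is the scaling at which a flexible
shell bends by an amount of order one.

Both questions are old. Ball \cite{Ball77} proved existence of minimizers for
polyconvex densities. His theorem does not apply to the St Venant-Kirchhoff
material, which is not polyconvex \cite{Raoult}. When $W(F)\to\infty$ as
$\det F\to0$, it is unknown in general whether minimizers are regular, whether
they satisfy the weak Euler-Lagrange equations, and whether their Jacobian is
bounded away from zero; all three problems are on the list \cite{Ball02}.
Positive answers are available for small data, where $\nabla u$ stays near one
fixed rotation, see Zhang \cite{Zhang} and, in homogenization, Neukamm and
Sch\"affner \cite{NS}. For thin plates, Monneau \cite{Monneau} constructed
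equilibria near solutions of the von K\'arm\'an equations, again with small
rotations.

A bent shell is not close to any single rigid motion. Accordingly, the
derivations of the bending theories in \cite{FJM, FJMM} do not assert that
three-dimensional minimizers exist, and Mora and Scardia \cite{MS} treat
physical growth conditions by replacing the Euler-Lagrange equations with
another stationarity condition. Our main result settles these questions for
free thin shells in the bending regime. Minimizers exist, they are continuously
differentiable up to the boundary, their Jacobian is close to $1$, and they
solve the equilibrium equations. To our knowledge this is new already for flat
plates, and the regularity is new also for polyconvex $W$.

\medskip

The same question has long been open for the two-dimensional nonlinear model of
Koiter \cite{Koiter, Ciarlet}. The general existence theorems known to us
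concern modified energies \cite{Anicic, CM, GGU}. We show that a modification
cannot be avoided, because Koiter's energy admits creases at no cost. For
example, it has no minimizer for a sphere under a uniform outward dead load,
however small.

\medskip

Our use of small cells follows the proof of the uniform Korn-Poincar\'e inequality by
Lewicka and M\"uller \cite{LM}, which builds on \cite{FJM}. They regard a thin
domain as a union of cells of size $h$, star-shaped with respect to balls of
comparable radius. On each cell Korn's inequality holds with a uniform constant,
and gives an infinitesimal rotation that changes from cell to cell. What the
cells cannot see is supplied by a limiting problem on $S$. Our argument has
a similar division. On a cell of small energy, the minimization is a perturbation of
linear elasticity around the rotation of that cell. The limiting problem on $S$
shows that every cell has small energy.

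Several other ingredients are borrowed. The comparison of $W$ with a smaller
density that agrees with it near the identity is used in \cite{CDKM, NS}. The
blow-up argument is modelled on Evans \cite{Evans}, and its reduction to a
Liouville theorem on Simon \cite{Simon}. That convergence of energies excludes
their concentration goes back, for plates, to \cite{FJM}.

\section{The main theorems}

Let $S\subset\R^3$ be a smooth, compact, connected and oriented surface, whose
boundary is smooth or empty. With $\vec n$ denoting its unit normal, put:
$$S^h=\{x+t\vec n(x);\ x\in S\setminus\partial S,\ -h/2<t<h/2\}.$$
We write $d(F)=\dist(F,SO(3))$ and work under two hypotheses:
\begin{itemize}
\item[{\bf (H1)}] $W:\R^{3\times3}\to[0,\infty]$ is a Borel function, of class
$\mathcal C^2$ near $SO(3)$, and for some $c_0>0$:
$$W(\Id)=0,\qquad W(RF)=W(F)\quad\forall R\in SO(3),\qquad W(F)\ge c_0\,d(F)^2.$$
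If $\partial S\ne\emptyset$, the tensor $L=D^2W(\Id)$ is isotropic.
\item[{\bf (H2)}] $\Phi:S\times\R^3\to\R$ is a Borel function, Lipschitz in the
second variable uniformly in the first, and $\Phi(\cdot,0)\in L^1(S)$. Moreover,
either $\int_S\Phi(x,c)\dd x\to\infty$ as $|c|\to\infty$, or
$\Phi(x,u)=-f(x)\cdot u$ with $\int_Sf=0$.
\end{itemize}
In the last case, that of dead loads, $J^h$ is translation invariant, and all
compactness statements are understood up to translations.

For an immersion $y:S\to\R^3$, let $g(y)$ and $b(y)$ be its first and second
fundamental forms. Those of $S$ itself are $g_0$ and $b_0$. Let
$\mathcal Q_2(x,G)$ be the minimum of $LF:F$ over the matrices $F$ whose
tangential minor at $x$ is $G$. The Kirchhoff functional is defined on the maps
$y\in W^{2,2}(S,\R^3)$ with $g(y)=g_0$, by:
$$\mathcal J(y)=\mathcal I(y;S)+\int_S\Phi(x,y)\dd x,\qquad
\mathcal I(y;S)=\frac1{24}\int_S\mathcal Q_2\big(x,b(y)-b_0\big)\dd x.$$

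\begin{theorem}\label{th1}
Assume {\bf (H1)} and {\bf (H2)}. For all sufficiently small $h>0$:
\begin{itemize}
\item[(i)] $J^h$ attains its minimum on $W^{1,2}(S^h,\R^3)$. Every minimizing
sequence has a subsequence converging strongly in $W^{1,2}$ to a minimizer.
\item[(ii)] Every minimizer $u^h$ belongs to
$\mathcal C^{1,1/4}(\overline{S^h},\R^3)$ and satisfies:
$$\dist\big(\nabla u^h,SO(3)\big)\le\eta(h)\qquad\mbox{ in }\overline{S^h},$$
where $\eta(h)\to0$ as $h\to0$. In particular, $\det\nabla u^h\ge1/2$.
\item[(iii)] If $\Phi$ is $\mathcal C^1$ in its second variable, then for all
$\phi\in\mathcal C^1(\overline{S^h},\R^3)$:
$$\frac1h\int_{S^h}DW(\nabla u^h):\nabla\phi
+h^2\int_S\fint_{-h/2}^{h/2}\partial_u\Phi(x,u^h)\cdot\phi\dd t\dd x=0.$$
\end{itemize}
Moreover, along a subsequence $h\to0$, we have
$\sup_{x,t}|u^h(x+t\vec n(x))-y(x)|\to0$ for some minimizer $y$ of $\mathcal J$.
\end{theorem}

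Stable states which are not global minimizers are captured as well:

\begin{theorem}\label{th2}
Assume {\bf (H1)} and {\bf (H2)}. Let $y_0$ be a strict local minimizer of
$\mathcal J$ in the uniform norm. Then for small $h$ there are local minimizers
$u^h$ of $J^h$ in the uniform norm, which have the properties in (ii) and (iii)
above and converge uniformly to $y_0$.
\end{theorem}

We now turn to Koiter's energy per unit thickness:
$$K^h(\psi)=\int_S\frac18\mathcal Q\big(g(\psi)-g_0\big)
+\frac{h^2}{24}\mathcal Q\big(b(\psi)-b_0\big)-f\cdot\psi\dd x.$$
Here $f\in L^2(S,\R^3)$ and $\mathcal Q(G)=2\mu_1|G|^2+\mu_2(\tr G)^2$, with
$\mu_1>0$, $\mu_2\ge0$, the norm and the trace being taken with respect to
$g_0$. Fix $p>2$. By a classical configuration we mean an immersion of $S$ of
class $W^{2,p}$.

\begin{theorem}\label{th3}
Let $h>0$ be arbitrary.
\begin{itemize}
\item[(i)] If $\psi$ minimizes $K^h$ among the classical configurations that
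agree with it near $\partial S$, then $b(\psi)=b_0$.
\item[(ii)] Let $S\subset\R^2$ be a plate and let $f_3\not\equiv0$. Then $K^h$
has no minimizer among classical configurations clamped along $\partial S$.
\item[(iii)] Let $\partial S=\emptyset$ and $f=-\kappa\Delta_S\,\mathrm{id}$,
with any $\kappa>0$. Then $K^h$ has no minimizer in any subset of
$W^{1,4}(S,\R^3)$ containing the smooth immersions, whichever nonnegative
extension of the bending term to the nonsmooth maps is chosen.
\end{itemize}
\end{theorem}

\section{Remarks and an outline of proofs}

\begin{remark}
Hypothesis {\bf (H1)} holds for the St Venant-Kirchhoff density, set equal to
$+\infty$ where $\det F\le0$. Away from $SO(3)$ it asks only for frame
indifference and the lower bound, so $W$ may blow up in any way as
$\det F\to0$. Theorem \ref{th1} also excludes a Lavrentiev gap between
$W^{1,2}$ and $\mathcal C^1$ deformations.
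\end{remark}

\begin{remark}
We do not solve the problems of \cite{Ball02} for general bodies and loads, and
we do not claim that $u^h$ is globally injective. The shell may rest on elastic
supports described by $\Phi$, but it is not clamped. Where a clamped face meets
a free one, the stress is in general unbounded already in the linear theory
\cite{Williams}, so Theorem \ref{th1} (ii) is not expected there. Isotropy is
used only at the edges of $S^h$, in Theorem \ref{liouville}.
\end{remark}

\begin{remark}
Theorem \ref{th3} is about minimization. It does not exclude solutions to
Koiter's equations, since the creases in its proof carry strains of order one on
small sets. Such creases are excluded in three dimensions, where the energy
controls the gradient of the field of local rotations \cite{FJM}, as it does in
the linear estimate of \cite{LM}.
\end{remark}

\noindent{\bf An outline of the proof of Theorem \ref{th1}.}

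We replace $W$ by a density $\Wt\le W$ with bounded second derivatives, which
equals $W$ near $SO(3)$. It suffices to show that the new problem has a
minimizer whose gradient lies in the set where $\Wt=W$. As $\Wt$ need not be
quasiconvex, we argue directly with a minimizing sequence $u_k$.

The rigidity estimate on a cell shows that the energy is coercive around each
affine map of small strain, also for variations that move the free boundary
(Lemma \ref{coercive}). This yields a decay of the mean oscillation of
$\nabla u_k$, from the scale $h$ down to a scale which vanishes as $k\to\infty$
(Lemma \ref{decay}). Strong convergence and regularity follow (Theorem
\ref{criterion}), provided that:
\begin{equation}\label{small}
\frac1{h^3}\int_{S^h\cap B(z,h)}d(\nabla u_k)^2\quad\mbox{ is small for all }z.
\end{equation}
The energy bound alone makes the quantity in (\ref{small}) only bounded. Its
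smallness is a consequence of minimality and of the limiting theory on $S$
(Lemma \ref{noconc}).

\medskip

Below, $C$ and $c$ are positive constants independent of $h$ and of the
deformation. In sections \ref{cells} and \ref{key} they depend only on $W$,
or on a fixed test function.

\section{An example where the minimum is not attained}

This section proves Theorem \ref{th3}, and is independent of the later ones.
We combine corrugations, in the manner of Nash and Kuiper, with a change of
parametrization.

\begin{lemma}\label{crease}
For every classical configuration $\psi$ there are classical configurations
$\psi_k$, equal to $\psi$ near $\partial S$, such that:
$$\psi_k\to\psi\quad\mbox{in }W^{1,4}(S),\qquad b(\psi_k)\to b_0\quad\mbox{in }L^2(S).$$
If $\psi$ is smooth, then so are the $\psi_k$.
\end{lemma}

\begin{proof}
{\bf 1.} Let $\psi$ be smooth in an interior coordinate patch $U$, with unit
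normal $\nu$, and let $a\in\mathcal C_c^\infty(U)$. We first add
$a\dd x_1\otimes\mathrm{d}x_1$ to $b(\psi)$, with arbitrarily small errors.

For small $\delta>0$ put $Z_\delta=\mathbf Z+(-\delta,\delta)$. Choose smooth
$1$-periodic functions $\gamma$ and $\tau$ with:
\begin{gather*}
\gamma''=1\mbox{ outside }Z_{\delta^2},\qquad|\gamma''|\le C\delta^{-2},\\
s+\tau(s)=\delta s\mbox{ for }|s|\le\delta,\qquad\delta\le1+\tau'\le2,\qquad
|\tau'|\le C\delta\mbox{ outside }Z_{2\delta}.
\end{gather*}
The map $s\mapsto s+\tau(s)$ takes $Z_\delta$ onto $Z_{\delta^2}$. Let
$\chi\in\mathcal C^\infty_c(U,[0,1])$ equal $1$ near the support of $a$, and
define:
$$\tilde\psi=\psi+k^{-2}a(x)\gamma(kx_1)\,\nu,\qquad
T(x)=\big(x_1+k^{-1}\chi(x)\tau(kx_1),\,x_2\big).$$
For fixed $\delta$ and large $k$, the map $\tilde\psi$ is an immersion and $T$
is an orientation preserving diffeomorphism of $U$. As $k\to\infty$ we have,
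uniformly:
$$\nabla\tilde\psi=\nabla\psi+o(1),\qquad
b(\tilde\psi)=b(\psi)+a\gamma''(kx_1)\dd x_1\otimes\mathrm{d}x_1+o(1).$$
The second fundamental form of $\tilde\psi\circ T$ is the pull-back
$T^*b(\tilde\psi)$. Since $\chi=1$ near the points where $a\circ T\neq0$, the
pull-back of the middle term above is:
$$(a\circ T)\,\gamma''\big(kx_1+\tau(kx_1)\big)\big(1+\tau'(kx_1)\big)^2
\dd x_1\otimes\mathrm{d}x_1.$$
If $kx_1\in Z_\delta$, the coefficient is bounded by $C\delta^{-2}\delta^2=C$.
Elsewhere the factor $\gamma''$ equals $1$. Hence $\nabla(\tilde\psi\circ T)$
and $b(\tilde\psi\circ T)$ are bounded independently of $\delta$, for large $k$.
Outside the set $\{kx_1\in Z_{2\delta}\}$, whose measure is $O(\delta)$, they
differ by $O(\delta)+o(1)$ from $\nabla\psi$ and from
$b(\psi)+a\dd x_1\otimes\mathrm{d}x_1$, respectively. It remains to take
$\delta$ small and then $k$ large.

\medskip

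{\bf 2.} Approximate $b_0-b(\psi)$ in $L^2$ by a smooth symmetric field supported
in the interior of $S$. By a partition of unity, this field is a finite sum of
terms $a\dd x_1\otimes\mathrm{d}x_1$, each in its own chart. An arbitrarily
small change in $W^{2,p}$, away from $\partial S$, makes $\psi$ smooth in all
these charts. We now apply step 1 to the terms one after another.
\end{proof}

\noindent{\bf Proof of Theorem \ref{th3}.}
Let $M$ denote $K^h$ with the bending term removed. It is continuous on
$W^{1,4}$, so $K^h(\psi_k)\to M(\psi)$ in Lemma \ref{crease}. This proves (i).

In the setting of (ii), a minimizer would have $b(\psi)=0$. Its normal is then
constant, and $\psi_3=0$ by the boundary condition. For
$\phi\in\mathcal C_c^\infty$ we get:
$$K^h(\psi+t\phi e_3)=K^h(\psi)-t\int_Sf_3\phi+O(t^2),$$
and hence $f_3=0$.

For (iii), let $\psi_*=(1+\epsilon)\,\mathrm{id}$ and
$s=(\mu_1+\mu_2)(2\epsilon+\epsilon^2)$, with $\epsilon>0$ chosen so that
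$(1+\epsilon)s=\kappa$. Then $f=-s\Delta_S\psi_*$. By convexity of $\mathcal Q$:
$$\frac18\mathcal Q\big(g(\psi)-g_0\big)\ge\frac18\mathcal Q\big(g(\psi_*)-g_0\big)
+\frac s2\big(|\nabla\psi|^2-|\nabla\psi_*|^2\big).$$
An integration by parts gives, for all $\psi\in W^{1,4}$:
$$K^h(\psi)\ge M(\psi)\ge M(\psi_*)+\frac s2\int_S|\nabla\psi-\nabla\psi_*|^2.$$
By Lemma \ref{crease}, the infimum of $K^h$ equals $M(\psi_*)$, so a minimizer
must be a translate of $\psi_*$. But $b(\psi_*)-b_0=\epsilon b_0$ does not
vanish identically on a closed surface. Thus $K^h(\psi_*)>M(\psi_*)$.\qed

\section{A truncation of $W$ and the rigidity on cells}\label{cells}

We work with the dilated shell $h^{-1}S^h$. The only property of this domain
that we need is the following:
\begin{itemize}
\item[{\bf (D)}] $\Omega\subset\R^3$ is open and bounded. For every
$x\in\overline\Omega$, the set $\Omega\cap B(x,1/4)$ is given by one or two
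inequalities $\rho_i>0$, where $\rho_i$ are smooth on $B(x,1/4)$ and:
$$1/2\le|\nabla\rho_i|\le2,\qquad|\nabla^2\rho_i|\le1,\qquad
\nabla\rho_1\cdot\nabla\rho_2=0.$$
Two inequalities are allowed only when $L$ is isotropic.
\end{itemize}
For small $h$ the domain $h^{-1}S^h$ satisfies {\bf (D)}. Indeed, let $\rho_1$
be the signed distance from the nearer of the two faces. Near the lateral
boundary, let $h\rho_2$ be the signed geodesic distance from $\partial S$ on a
smooth extension of $S$, continued as a constant along the normals.

Put $r_0=1/32$. By a cell we mean a set:
$$D(x,r)=\Omega\cap B(x,r),\qquad x\in\overline\Omega,\quad0<r\le r_0.$$

\begin{lemma}\label{star}
Each cell $D(x,r)$ is star-shaped with respect to a ball $B(x+r\xi/2,r/8)$,
where $|\xi|=1$.
\end{lemma}

\begin{proof}
Choose a unit vector with
$\xi\cdot\nabla\rho_i(x)\ge|\nabla\rho_i(x)|/\sqrt2$ for each $i$. For $z'$ in
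the stated ball, Taylor's formula gives $\rho_i(z')\ge r/9-r^2/2\ge r/16$. If
$z\in D(x,r)$ and $t\in[0,1)$, then:
$$\rho_i\big((1-t)z+tz'\big)\ge(1-t)\rho_i(z)+t\big(r/16-2r^2\big)>0.\qedhere$$
\end{proof}

Consequently $|D(x,r)|\ge cr^3$, and both the scaled Poincar\'e inequality and
the rigidity estimate of Theorem \ref{fjm} hold on all cells with uniform
constants.

\medskip

Fix $d_0>0$ such that $d^2$ is smooth and $W$ is $\mathcal C^2$ on
$\{d<3d_0\}$. Let $\chi$ be a smooth function of $d^2$ with values in $[0,1]$,
equal to $1$ on $\{d\le d_0\}$ and to $0$ on $\{d\ge2d_0\}$. Choose $c_1>0$ so
that $c_1(1+|F|^2)\le c_0d(F)^2$ on $\{d\ge d_0\}$, and define:
$$\Wt(F)=\chi(F)W(F)+\big(1-\chi(F)\big)c_1(1+|F|^2).$$
This density is frame indifferent, its Hessian is bounded and uniformly
continuous, and:
\begin{equation}\label{Wt}
c\,d^2\le\Wt\le W,\qquad\Wt=W\quad\mbox{on }\{d\le d_0\}.
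\end{equation}
We denote its Taylor remainder by:
$$\mathcal R(A,G)=\Wt(A+G)-\Wt(A)-D\Wt(A):G.$$

\begin{lemma}\label{coercive}
Let $|A-\Id|$ be sufficiently small, depending only on $W$. If
$\phi\in W^{1,2}(D(x,2r),\R^3)$ vanishes outside $B(x,r)$, then:
$$\int_{D(x,2r)}\mathcal R(A,\nabla\phi)\ge c\int_{D(x,2r)}|\nabla\phi|^2.$$
No condition is imposed on $\phi$ along $\partial\Omega$.
\end{lemma}

\begin{proof}
Theorem \ref{fjm} gives $R\in SO(3)$ with
$\int|\Id+\nabla\phi-R|^2\le C\int d(\Id+\nabla\phi)^2$. By Lemma \ref{star},
$\nabla\phi$ vanishes on a fixed fraction of $D(x,2r)$. Therefore
$r^3|\Id-R|^2$ obeys the same bound, and:
$$\int|\nabla\phi|^2\le C\int d(\Id+\nabla\phi)^2\le C\int\mathcal R(\Id,\nabla\phi),$$
because $\mathcal R(\Id,G)=\Wt(\Id+G)$. If $m$ is the modulus of continuity of
$D^2\Wt$, then $|\mathcal R(A,G)-\mathcal R(\Id,G)|\le m(|A-\Id|)|G|^2$ for all
$G$. This error is absorbed when $A$ is close to $\Id$.
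\end{proof}

\section{The key estimates}\label{key}

Let $\Omega$ satisfy {\bf (D)} and let $\sigma\ge0$. We call
$u\in W^{1,2}(\Omega,\R^3)$ a $\sigma$-minimizer if:
\begin{equation}\label{sigma}
\int_\Omega\Wt(\nabla u)\le\int_\Omega\Wt(\nabla u+\nabla\phi)
+\int_\Omega|\phi|+\sigma\qquad\forall\phi\in W^{1,2}(\Omega,\R^3).
\end{equation}
The mean value and the mean oscillation of $\nabla u$ on a cell are:
$$A(x,r)=\fint_{D(x,r)}\nabla u,\qquad
e(x,r)=\Big(\fint_{D(x,r)}|\nabla u-A(x,r)|^2\Big)^{1/2}.$$
Since the volumes of $D(x,r)$ and $D(x,r/2)$ are comparable:
\begin{equation}\label{tele}
|A(x,r/2)-A(x,r)|\le Ce(x,r).
\end{equation}

\begin{lemma}\label{decay}
There is an integer $N$, depending only on $W$, with the following property.
Let $u$ be a $\sigma$-minimizer, let $x\in\overline\Omega$, and let
$r,\lambda>0$ satisfy:
\begin{gather*}
2^Nr\le r_0,\qquad r^{1/2}\le\lambda\le1/N,\qquad\sigma\le\lambda^2r^3/N,
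\qquad d(A(x,r))\le1/N,\\
e(x,2^ir)\le2^{i/4}\lambda\qquad\mbox{for }i=0,\ldots,N.
\end{gather*}
Then $e(x,r/2)\le\lambda/2$.
\end{lemma}

\begin{proof}
{\bf 1.} Suppose that the assertion fails for each $N=j$, with some domain
$\Omega^j$ and some $u_j,x_j,r_j,\lambda_j$. Then $r_j$, $\lambda_j$ and
$r_j/\lambda_j$ tend to $0$. After composing $u_j$ with rotations, we may assume
that $A_j=A(x_j,r_j)\to\Id$. On $\Omega_j=(\Omega^j-x_j)/r_j$ define:
$$v_j(z)=\frac{u_j(x_j+r_jz)-r_jA_jz-c_j}{\lambda_jr_j},$$
where $c_j$ is such that $v_j$ has mean zero on $\Omega_j\cap B_1$. By
(\ref{tele}):
\begin{equation}\label{growth}
\fint_{\Omega_j\cap B_R}|\nabla v_j|^2\le CR^{1/2}\qquad\mbox{for }1\le R\le2^j.
\end{equation}

On each fixed ball and for large $j$, the set $\Omega_j$ is given by the
positivity of the rescaled and normalized defining functions:
$$\hat\rho_i^j(z)=\delta_i^j+n_i^j\cdot z+O(r_j|z|^2),\qquad
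\nabla\hat\rho_i^j(z)=n_i^j+O(r_j|z|),$$
where $\delta_i^j\ge0$ and the $n_i^j$ are orthonormal. Along a subsequence,
$n_i^j\to n_i$ and $\delta_i^j\to\delta_i\in[0,\infty]$. We discard the indices
with $\delta_i=\infty$ and put:
$$K=\{z;\ \delta_i+n_i\cdot z>0\mbox{ for the remaining }i\}.$$
This is $\R^3$, a half-space or a right-angled wedge. The maps
$z\mapsto z+\sum_i(\hat\rho_i^j(z)-\delta_i-n_i\cdot z)n_i$ converge to the
identity in $\mathcal C^1_{loc}$ and locally carry $\Omega_j$ onto $K$. We use
them to regard the $v_j$ as functions on $K$. For a further subsequence,
$v_j\to v$ weakly in $W^{1,2}_{loc}(\overline K)$, and hence strongly in
$L^2_{loc}(\overline K)$ and in $L^2_{loc}(\partial K)$. The limit inherits the
bound (\ref{growth}) for all $R\ge1$.

\medskip

{\bf 2.} Define:
$$w_j(G)=\lambda_j^{-2}\mathcal R(A_j,\lambda_jG),\qquad
P_j=\lambda_j^{-1}D\Wt(A_j).$$
Then $|w_j(G)|\le C|G|^2$ and $|D^2w_j|\le C$. For $\phi$ of bounded support,
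(\ref{sigma}) becomes:
\begin{equation}\label{blow}
\int_{\Omega_j}w_j(\nabla v_j)-w_j(\nabla v_j+\nabla\phi)
\le\int_{\Omega_j}P_j:\nabla\phi+\frac{r_j}{\lambda_j}\int_{\Omega_j}|\phi|+\frac1j.
\end{equation}
Fix $\phi\in\mathcal C_c^\infty(\R^3,\R^3)$ and apply (\ref{blow}) to
$\pm t\phi$. Letting $j\to\infty$ and then $t\to0$, we obtain:
\begin{equation}\label{EL}
\int_{\Omega_j}\big(Dw_j(\nabla v_j)+P_j\big):\nabla\phi\longrightarrow0.
\end{equation}
We have $|Dw_j(G)-LG|\le m(|A_j-\Id|+\lambda_j|G|)|G|$, with the bounded modulus
$m$ of $D^2\Wt$. Consequently, the first part of the integral in (\ref{EL})
converges to $\int_KL\nabla v:\nabla\phi$.

The second part equals $-\int_{\partial\Omega_j}P_jn\cdot\phi$, where $n$ is the
inner normal. Since $r_j|P_j|\to0$, on the $i$-th face there holds
$P_jn=P_jn_i^j+o(1)$, locally uniformly. Take $\phi$ supported near a point of
this face and away from the other one. Then (\ref{EL}) shows that $P_jn_i^j$ is
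bounded, so we may assume that $P_jn_i^j\to t_i$.

By frame indifference, the matrices $A_j^{-1}P_j$ are symmetric. If $K$ is a
wedge, this gives $n_2\cdot t_1=n_1\cdot t_2$. In all cases we can therefore
find a symmetric matrix $\Sigma$ with $\Sigma n_i=t_i$ for each face, and
(\ref{EL}) becomes:
$$\int_K(L\nabla v+\Sigma):\nabla\phi=0\qquad\forall\phi\in\mathcal C_c^\infty(\R^3,\R^3).$$
The tensor $L$ is invertible on symmetric matrices. Theorem \ref{liouville},
applied to $v(z)+(L^{-1}\Sigma)z$, implies that $v$ is affine.

\medskip

{\bf 3.} Replace $v_j$ by $v_j-v$ and $A_j$ by $A_j+\lambda_j\nabla v$, and
redefine $w_j$ and $P_j$ accordingly. The matrices $P_j$ change by a bounded
amount. Thus (\ref{blow}) still holds and $P_jn$ is still locally bounded on
$\partial\Omega_j$, while now $v_j$ and their traces tend to $0$ in $L^2_{loc}$.

Let $1/2<s<t<1$, and let $\zeta\in\mathcal C_c^\infty(B_t)$ equal $1$ on $B_s$.
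In what follows, all balls are intersected with $\Omega_j$. We use (\ref{blow})
with $\phi=-\zeta v_j$. Its right hand side tends to $0$, because the first term
is a boundary integral. Hence:
$$\int_{B_s}w_j(\nabla v_j)\le C\int_{B_t\setminus B_s}|\nabla v_j|^2+o(1).$$
On the other hand, Lemma \ref{coercive} gives, after scaling:
$$c\int_{B_s}|\nabla v_j|^2\le\int_{B_2}w_j\big(\nabla(\zeta v_j)\big)
\le\int_{B_s}w_j(\nabla v_j)+C\int_{B_t\setminus B_s}|\nabla v_j|^2+o(1).$$
Let $\mu$ be a weak-$*$ limit of the measures $|\nabla v_j|^2\dd z$ on $B_2$. We
have shown that $\mu(B_s)\le C\mu(\overline{B_t}\setminus B_s)$, with $C$
independent of $s$ and $t$. Choose $s$ with $\mu(\partial B_s)=0$ and let $t$
decrease to $s$. Then $\mu(B_s)=0$, so that:
$$\lambda_j^{-2}e(x_j,r_j/2)^2\le\fint_{B_{1/2}}|\nabla v_j|^2\longrightarrow0.$$
This contradicts $e(x_j,r_j/2)>\lambda_j/2$.
\end{proof}

Iterating the lemma gives compactness and regularity at the same time:

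\begin{theorem}\label{criterion}
For every $\eta>0$ there is $\epsilon>0$, depending only on $\eta$ and $W$, such
that the following holds. Let $\Omega$ satisfy {\bf (D)}, and let $u_k$ be
$\sigma_k$-minimizers, with $\sigma_k\to0$, which converge weakly in
$W^{1,2}(\Omega)$ to $u$. Assume that:
\begin{equation}\label{eps}
\int_{D(x,r_0)}d(\nabla u_k)^2\le\epsilon\qquad\forall x\in\overline\Omega\quad\forall k.
\end{equation}
Then $u_k\to u$ strongly in $W^{1,2}(\Omega)$,
$u\in\mathcal C^{1,1/4}(\overline\Omega)$, and $d(\nabla u)\le\eta$ in
$\overline\Omega$.
\end{theorem}

\begin{proof}
{\bf 1.} We denote by $A_k$ and $e_k$ the quantities associated with $u_k$. Take
a small $\lambda_0>0$, to be fixed below, and put:
$$s_0=\min\{2^{-N}r_0,\lambda_0^2\},\qquad s_n=2^{-n}s_0,\qquad
\lambda_n=2^{-n/4}\lambda_0\qquad(n\ge-N).$$
By Theorem \ref{fjm} on $D(x,r_0)$, we can choose $\epsilon$ so small that
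(\ref{eps}) implies $d(A_k(x,s_0))\le\lambda_0$ and $e_k(x,s_n)\le\lambda_0$ for
$-N\le n\le0$.

Let $n\ge0$ and suppose that $e_k(x,s_l)\le\lambda_l$ for $-N\le l\le n$.
Summing (\ref{tele}), we get:
\begin{equation}\label{near}
d\big(A_k(x,s_n)\big)\le C_*\lambda_0,
\end{equation}
with a universal $C_*\ge1$. We fix $\lambda_0$ so that
$C_*\lambda_0\le\min\{\eta,1/N\}$. As $s_n^{1/2}\le\lambda_n$, Lemma \ref{decay}
applies with $r=s_n$ and $\lambda=\lambda_n$, provided that
$\sigma_k\le\lambda_n^2s_n^3/N$. It gives
$e_k(x,s_{n+1})\le\lambda_n/2\le\lambda_{n+1}$. By induction, for each $n$ and
all sufficiently large $k$, we have (\ref{near}) and:
\begin{equation}\label{camp}
e_k(x,s_n)\le\lambda_n\qquad\forall x\in\overline\Omega.
\end{equation}

{\bf 2.} Both (\ref{near}) and (\ref{camp}) pass to the weak limit $u$, for all
$n$. Campanato's characterization of H\"older spaces shows that
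$\nabla u\in\mathcal C^{0,1/4}(\overline\Omega)$, and then (\ref{near}) gives
$d(\nabla u)\le\eta$.

Finally, cover $\Omega$ by finitely many cells of radius $s_n$, with overlap
bounded independently of $n$. On each of them the mean values of $\nabla u_k$
converge to that of $\nabla u$. By (\ref{camp}):
$$\limsup_{k\to\infty}\int_\Omega|\nabla u_k-\nabla u|^2\le C|\Omega|\lambda_n^2,$$
and we let $n\to\infty$.
\end{proof}

\section{A proof of the existence theorems}

Let $\widetilde E^h(u)=\frac1h\int_{S^h}\Wt(\nabla u)$, and let $\widetilde J^h$
be the functional (\ref{J}) with $W$ replaced by $\Wt$. The two densities have
the same Kirchhoff functional $\mathcal J$.

Denote by $\bar u$ the mean value of $u$ with respect to $\mathrm{d}t\dd x$.
The Poincar\'e inequality holds on $S^h$ with a constant independent of $h$, as
is seen by stretching the normal variable. By {\bf (H2)} and (\ref{Wt}):
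$$\widetilde J^h(u)\ge\widetilde E^h(u)-Ch^2\big(1+\widetilde E^h(u)^{1/2}\big)
+h^2\int_S\Phi(x,\bar u)\dd x.$$
The last integral is bounded from below, and $\widetilde J^h(\mathrm{id})\le Ch^2$.
Hence the infimum of $\widetilde J^h$ is finite, and every $u$ with:
\begin{equation}\label{almost}
\widetilde J^h(u)\le\inf\widetilde J^h+h^3
\end{equation}
satisfies the bounds:
\begin{equation}\label{apriori}
\widetilde E^h(u)\le Ch^2,\qquad|\bar u|\le C.
\end{equation}
In the case of dead loads, the second one holds after a translation.

\begin{lemma}\label{noconc}
For every $\epsilon>0$ and all sufficiently small $h$, condition (\ref{almost})
implies:
$$\int_{S^h\cap B(z,h)}d(\nabla u)^2\le\epsilon h^3\qquad\forall z\in\overline{S^h}.$$
\end{lemma}

\begin{proof}
Otherwise there are sequences $h\to0$, $u^h$ and $z_h\to x_0\in S$, for which
(\ref{almost}) holds and the conclusion fails. By (\ref{apriori}) and Theorem
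\ref{fjmm} (i), a subsequence of $u^h$ converges to an isometric immersion $y$.
Since $\Phi$ is Lipschitz, the load terms divided by $h^2$ converge to
$\int_S\Phi(x,y)$. The same is true for the recovery sequence of $y$ in Theorem
\ref{fjmm} (ii). Comparing $u^h$ with that sequence in (\ref{almost}), we get:
$$\limsup_{h\to0}h^{-2}\widetilde E^h(u^h)\le\mathcal I(y;S).$$

Now apply Theorem \ref{fjmm} (i) on $S_\rho=S\setminus B(x_0,\rho)$, which for
small $\rho>0$ is a connected surface with Lipschitz boundary. For small $h$,
the shell around $S_\rho$ does not meet $B(z_h,h)$. By (\ref{Wt}), this ball
contributes at least $c\epsilon$ to $h^{-2}\widetilde E^h(u^h)$. Thus:
$$\mathcal I(y;S_\rho)+c\epsilon\le\mathcal I(y;S).$$
As $\rho\to0$ we reach a contradiction, because $b(y)\in L^2(S)$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{th1}.}

\noindent{\bf 1.} Fix $\eta\in(0,d_0)$ and take $\epsilon$ from Theorem
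\ref{criterion}. Let $h$ be so small that Lemma \ref{noconc} applies and that
$\Omega=h^{-1}S^h$ satisfies {\bf (D)}. Let $u_k$ be any minimizing sequence of
$\widetilde J^h$. We may assume that it satisfies (\ref{almost}) and, by
(\ref{apriori}), that it converges weakly in $W^{1,2}(S^h)$ to some $u$.

Consider $\hat u_k(z)=h^{-1}u_k(hz)$ on $\Omega$. We have
$h^{-2}\widetilde E^h(u_k)=\int_\Omega\Wt(\nabla\hat u_k)$. Adding $\phi$ to
$\hat u_k$ changes the load term, divided by $h^2$, by at most
$Ch^3\int_\Omega|\phi|$. So if $Ch^3\le1$, then $\hat u_k$ is a
$\sigma_k$-minimizer, with:
$$\sigma_k=h^{-2}\big(\widetilde J^h(u_k)-\inf\widetilde J^h\big)\longrightarrow0.$$
Condition (\ref{eps}) follows from Lemma \ref{noconc}. By Theorem
\ref{criterion}, $u_k\to u$ strongly in $W^{1,2}$, the limit is of class
$\mathcal C^{1,1/4}(\overline{S^h})$, and $d(\nabla u)\le\eta$. Since
$\widetilde J^h$ is continuous on $W^{1,2}$, it is minimized by $u$.

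\medskip

{\bf 2.} In view of (\ref{Wt}) and $\eta<d_0$, for every competitor $u'$ we have:
$$J^h(u)=\widetilde J^h(u)\le\widetilde J^h(u')\le J^h(u').$$
Hence $u$ minimizes $J^h$, and the two functionals have the same minimum value.
It follows that each minimizing sequence of $J^h$ is also minimizing for
$\widetilde J^h$, so that step 1 applies to it. This proves (i). Applied to a
constant sequence it proves (ii), as $\eta$ was arbitrary.

By (ii), $\nabla u^h$ takes values in a compact subset of the region where $W$
is $\mathcal C^2$. We may therefore differentiate $J^h(u^h+t\phi)$ at $t=0$,
which gives (iii).

Finally, (\ref{apriori}) and Theorem \ref{fjmm} show that a subsequence of $u^h$
converges to a minimizer $y$ of $\mathcal J$. The convergence is uniform,
because by (ii) the maps $u^h$ are uniformly Lipschitz.\qed

\bigskip

\noindent{\bf Proof of Theorem \ref{th2}.}
We adapt the localization argument of Kohn and Sternberg \cite{KS}. Let $y_0$ be
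the unique minimizer of $\mathcal J$ among isometric immersions with
$\|y-y_0\|_{L^\infty}\le2\delta$. For $\Lambda>0$ consider the potential:
$$\Phi_\Lambda(x,u)=\Phi(x,u)+\Lambda\big(|u-y_0(x)|-\delta\big)_+,$$
which satisfies {\bf (H2)}. Isometric immersions are uniformly Lipschitz, so
$\|y-y_0\|_{L^\infty}>2\delta$ implies that $\int_S(|y-y_0|-\delta)_+$ is
bounded from below by a positive constant independent of $y$. Also,
$\mathcal J$ is bounded from below. For large $\Lambda$, the map $y_0$ is hence
the unique global minimizer of the Kirchhoff functional with the potential
$\Phi_\Lambda$.

Theorem \ref{th1} provides minimizers $u^h$ of (\ref{J}) with this potential.
They satisfy (ii) and converge uniformly to $y_0$. For small $h$, the added term
vanishes on all $u$ with $\|u-u^h\|_{L^\infty}<\delta/2$. Thus $u^h$ minimizes
$J^h$ among such $u$, and (iii) follows as before.\qed

\section{Appendix A - The rigidity estimate and the bending theory}

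We state here the two results on nonlinear elasticity that were used above.

\begin{theorem}[\cite{FJM}, Theorem 3.1]\label{fjm}
Let $D\subset\R^3$ be contained in a ball of radius $r$ and star-shaped with
respect to a ball of radius $r/8$. For every $u\in W^{1,2}(D,\R^3)$ there is
$R\in SO(3)$ such that:
$$\int_D|\nabla u-R|^2\le C\int_Dd(\nabla u)^2,$$
where $C$ is a universal constant.
\end{theorem}

The constant in \cite{FJM} is scale invariant, and it is uniform on families of
uniformly bi-Lipschitz images of a ball. After scaling, the domains above form
such a family. The linear counterpart of this statement is in Appendix B of
\cite{LM}.

In the next theorem, we say that $u^h$ converges to $y:S\to\R^3$ if the maps
$(x,t)\mapsto u^h(x+ht\vec n(x))$ converge to $y(x)$ in
$W^{1,2}(S\times(-1/2,1/2))$.

\begin{theorem}[\cite{FJMM}, see also Theorem 3.1 in \cite{LP}]\label{fjmm}
Let $S$ be a smooth, compact, connected and oriented surface, with Lipschitz or
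empty boundary.
\begin{itemize}
\item[(i)] If $\widetilde E^h(u^h)\le Ch^2$, then up to translations and a
subsequence, $u^h$ converges to an isometric immersion $y\in W^{2,2}(S,\R^3)$,
and $\mathcal I(y;S)\le\liminf h^{-2}\widetilde E^h(u^h)$.
\item[(ii)] Every isometric immersion $y\in W^{2,2}(S,\R^3)$ is the limit of a
sequence $u^h$ with $h^{-2}\widetilde E^h(u^h)\to\mathcal I(y;S)$.
\end{itemize}
\end{theorem}

\section{Appendix B - The Liouville theorem for the traction problem}

Recall that by {\bf (H1)}, the tensor $L$ vanishes on skew-symmetric matrices and
is positive definite on symmetric ones.

\begin{theorem}\label{liouville}
Let $K$ be $\R^3$, a half-space or a right-angled wedge. In the last case assume
that $L$ is isotropic. Let $v\in W^{1,2}_{loc}(\overline K,\R^3)$ satisfy:
\begin{equation}\label{traction}
\int_KL\nabla v:\nabla\phi=0\qquad\forall\phi\in\mathcal C_c^\infty(\R^3,\R^3),
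\end{equation}
and let $\int_{K\cap B_R}|\nabla v|^2\le CR^{7/2}$ for $R\ge1$. Then $v$ is affine.
\end{theorem}

\begin{proof}
{\bf 1.} After a translation, $K$ is a cone. By Korn's inequality on
$K\cap B_2$ and scaling, $\int_K|\nabla\phi|^2\le C\int_KL\nabla\phi:\nabla\phi$
for all $\phi$ of bounded support. If $w$ solves (\ref{traction}) and $\zeta$ is
a cut-off function, then testing with $\zeta^2w$ gives:
$$\int_KL\nabla(\zeta w):\nabla(\zeta w)=\int_KL(w\otimes\nabla\zeta):(w\otimes\nabla\zeta).$$
Consequently:
$$\int_{K\cap B_R}|\nabla w|^2\le CR^{-2}\int_{K\cap B_{2R}}|w|^2.$$
Let $\tau,\tau'$ be directions in which $K$ is translation invariant. By
difference quotients, $\partial_\tau v$ and $\partial_\tau\partial_{\tau'}v$
solve (\ref{traction}), and:
$$\int_{K\cap B_R}|\nabla\partial_\tau v|^2\le CR^{3/2},\qquad
\int_{K\cap B_R}|\nabla\partial_\tau\partial_{\tau'}v|^2\le CR^{-1/2}.$$
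So $\partial_\tau\partial_{\tau'}v$ is constant, and the growth bound on
$\nabla v$ forces it to vanish. This settles the case $K=\R^3$.

If $K=\{z_3>0\}$, then $\partial_1v$ and $\partial_2v$ are solutions depending on
$z_3$ only. Such a solution $w$ satisfies $L(w'\otimes e_3)e_3=0$, whence
$w'=0$. Now $\nabla v$ depends on $z_3$ only, so $(L\nabla v)e_3=0$ and
$\partial_3v$ is constant as well.

\medskip

{\bf 2.} Let $K=\{z_1>0,\,z_2>0\}$, and assume first that $v$ does not depend on
$z_3$. By isotropy, $v_3$ is harmonic with zero Neumann data. Its even
reflection is an entire harmonic function of subquadratic growth, hence a
constant.

The planar stress of $(v_1,v_2)$, extended by zero, is divergence free in
$\R^2$. It therefore equals $\mathrm{cof}\,\nabla^2\Theta$, for an Airy function
$\Theta\in W^{2,2}_{loc}(\R^2)$ vanishing outside the quadrant. Inside the
quadrant, $\Theta$ is biharmonic. In polar coordinates, write
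$\Theta=r\Psi(t,\theta)$ with $t=\log r$. Then on $\R\times(0,\pi/2)$:
$$\big((\partial_t+1)^2+\partial_\theta^2\big)\big((\partial_t-1)^2+\partial_\theta^2\big)\Psi=0,
\qquad\Psi=\partial_\theta\Psi=0\quad\mbox{for }\theta=0,\pi/2.$$
The Poincar\'e inequality in $\theta$ and the growth bound show that $\Psi$ is
of class $W^{2,2}$ on $\{t<0\}$, and that $e^{-3t/2}\Psi$ is of class $W^{2,2}$
on $\{t>0\}$. By the theorem of Kondratiev \cite{Kondratiev}, any such solution
vanishes, provided that there is no nonzero solution of the form
$e^{\lambda t}\psi(\theta)$ with $0\le\mathrm{Re}\,\lambda\le3/2$.

We check this last condition. For $\lambda=0$ and $\lambda=1$, the function
$\psi$ is a combination of $\cos\theta,\sin\theta,\theta\cos\theta,\theta\sin\theta$,
respectively of $1,\theta,\cos2\theta,\sin2\theta$, and the four boundary
conditions give $\psi=0$. For the other $\lambda=\alpha+i\beta$ in the strip,
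they lead to the classical equation \cite{Williams}:
$$\sin(\pi\lambda/2)=\pm\lambda.$$
If $0\le\alpha\le1$ and $\lambda\ne0,1$, there is no root, because:
$$|\sin(\pi\lambda/2)|^2=\sin^2(\pi\alpha/2)+\sinh^2(\pi\beta/2)>|\lambda|^2.$$
If $1<\alpha\le3/2$, comparing the real parts selects the plus sign. The
imaginary parts then give $\cos(\pi\alpha/2)\sinh(\pi\beta/2)=\beta$, so that
$\beta=0$. But $\sin(\pi\alpha/2)<\alpha$. We conclude that $\Theta=0$, and so
$(v_1,v_2)$ is an infinitesimal rigid motion.

\medskip

{\bf 3.} For a general $v$ on the wedge, step 1 shows that $\partial_3v$ is a
solution independent of $z_3$, to which step 2 applies. It is thus affine, and
by the growth bound it is a constant vector $b$. The linear maps
$z\mapsto(sL^{-1}(e_3\otimes e_3)+A)z$, with $s\in\R$ and $A$ skew-symmetric,
solve (\ref{traction}). The $33$ entry of $L^{-1}(e_3\otimes e_3)$ is positive,
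so one of these maps has the derivative $b$ in the direction $e_3$. Subtracting
it from $v$, we are back in step 2.
\end{proof}

\end{document}
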